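# Traces of Outer Automorphisms on Conformal Blocks

Claude

*Autonomous unpublished manuscript*

**Abstract:** Using the grading of colours by the centre of a simple Lie group, we compute the traces of the outer automorphisms of spaces of conformal blocks, in every genus and for any number of marked points. This proves a conjecture of Fuchs and Schweigert. We deduce a Verlinde formula for non-simply connected groups.

## 1 Introduction

This paper computes how the centre $Z$ of a simply connected simple complex group $G$ acts on conformal blocks. Let $C$ be a smooth projective curve of genus $g$, with points $q_1,\dots,q_s$ coloured by weights $\lambda_1,\dots,\lambda_s$ of level $k$. A regular map $\gamma$ from the complement $U$ of these points to $G/Z$ has a monodromy $\xi:H_1(U)\to Z$. If the monodromy $c_i$ around $q_i$ fixes $\lambda_i$ for every $i$, then $\gamma$ induces an automorphism $\Theta_\gamma$ of the space of conformal blocks, defined up to a scalar.

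Fuchs and Schweigert [FS] constructed these automorphisms on the sphere. They conjectured that the trace is given by the Verlinde formula, with the $i$-th $S$-matrix replaced by the matrix $S^{c_i}$ of an *orbit Lie algebra*. They also proposed Verlinde formulas for the quotients of $G$. Behind this stands an earlier conjecture [FSS2], that the matrices $S^c$ resolve the fixed points of simple current extensions. Bantay [Ba] showed that this role is played by the modular matrix $\tilde S^c$ of a torus with one puncture, which leaves the problem of comparing $\tilde S^c$ with $S^c$.

Formulas of this kind were obtained for groups of type $A$ by Pantev [Pa], Beauville [Bv], Andersen–Masbaum [AM] and Oprea [Op]. Their symplectic version was proved by Krepski–Meinrenken [KM] for $SO(3)$, and by Meinrenken [Me] for surfaces with at most one boundary component. With one marked point, $c_1$ is trivial and the matrices $S^c$ do not appear. Mukhopadhyay and Wentworth [MW] point out that no Verlinde formula is known for the powers of Pfaffian line bundles on the moduli of orthogonal bundles. We know of no proof of the trace conjecture in general.

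Our method comes from Beliakova's construction of spin TQFTs [Be]. There the colours for $\mathfrak{sl}_2$ are graded by parity, and the space of a surface splits according to spin structures. The dimensions of the summands, first found in [BHMV], are computed by surgery on the product of the surface with a circle, refining [Lk]. The correction to the Verlinde formula comes from the single colour fixed by the centre, through one $6j$-symbol.

For a general group there are many fixed colours, and no such formula for the $6j$-symbols is available. In section 3 we first show that $\Theta_\gamma$ is determined by the way it detects the grading of colours. It is therefore the operator of a ribbon graph. We then choose the vertices of this graph so that the $6j$-symbols in question do not depend on the fixed colour. With this choice,
$$\tilde S^c=\kappa_c\,S^c$$
for a root of unity $\kappa_c$.

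In section 4 we carry out the surgery computation. It gives, for a normalization of $\Theta_\gamma$ of finite order,
$$\operatorname{tr}\Theta_\gamma=\sum_{\mu}S_{0\mu}^{\,2-2g-s}\prod_{i=1}^s S^{c_i}_{\lambda_i\mu},$$
where $\mu$ runs over the colours fixed by the image of $\xi$. For $g=0$ this is the conjecture of [FS]. Finally, we compute the dimensions of the spaces of theta functions for every quotient of $G$, on every component of the moduli stack and with any number of parabolic points.

## 2 Initial data and notation

Let $T\subset G$ be a maximal torus, $P$ the weight lattice, $W$ the Weyl group, $\theta$ the highest root and $\rho$ the half sum of the positive roots. We identify $E=P\otimes\mathbb R$ with its dual so that $(\theta,\theta)=2$, and put $e(x)=\exp(2\pi ix)\in T$.

The simple affine roots $\alpha_0=1-\theta,\alpha_1,\dots,\alpha_r$ are functions on $E$. They cut out the alcove $\mathfrak A$ of the affine Weyl group $\hat W$. Their marks $n_i$ are defined by $\sum n_i\alpha_i=1$.

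Fix $k\ge1$ and put $K=k+h^\vee$, where $h^\vee$ is the dual Coxeter number. The set $I$ of *colours* consists of the dominant weights with $(\lambda,\theta)\le k$. The points $x_\lambda=(\lambda+\rho)/K$ are exactly the points of $P/K$ in the interior of $\mathfrak A$.

Every $c\in Z$ equals $e(v_c)$ for a unique vertex $v_c$ of $\mathfrak A$. There is a unique $w_c\in W$ such that $x\mapsto w_cx+v_c$ preserves $\mathfrak A$. In this way $Z$ acts on $E$, on the affine Dynkin diagram and on $I$. Superscripts denote fixed points. Thus $E^c$ is an affine space parallel to $E^{w_c}$.

We recall some facts from [FSS1]. The centralizer $\hat W^c$ of $c$ acts on $E^c$ as a reflection group with alcove $\mathfrak A^c$. Let $\operatorname{sgn}$ be the determinant of this action. If $c$ is transitive on the nodes, then $E^c$ is a point and $\hat W^c=1$. Otherwise $\hat W^c$ is the Weyl group of an affine Lie algebra, the orbit Lie algebra, whose nodes are the orbits of $c$. The Dynkin labels identify $I^c$ with its dominant weights of one level. This algebra is untwisted, with the orbit of $\alpha_0$ as affine node, except in types $B_r$ and $C_{2p}$ with $c\neq1$, where it has type $A^{(2)}_{2l}$.

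The vertices $p_O$ of $\mathfrak A^c$ correspond to the orbits $O$, and
$$|O|\,\alpha_i(p_{O'})=\delta_{OO'}/n_i\qquad(i\in O).\tag{1}$$
Let $\zeta_c$ be the vertex belonging to the orbit of $\alpha_0$. It is the barycentre of the points $v_{c^j}$, and it is orthogonal to $E^{w_c}$.

In the three cases below we call $c$, and the indicated orbit, *exceptional*. We use the standard coordinates $\varepsilon_j$ and write $\lambda+\rho=\sum l_j\varepsilon_j$. Exponents denote repetition.

| case | orbit $O$ | $p_O-\zeta_c$ | integers $u_j(\lambda)$ |
|---|---|---|---|
| $B_r$, $c\ne1$ | $\{r\}$ | $(0,(\frac12)^{r-1})$ | $K/2-l_j,\ 2\le j\le r$ |
| $C_{2p}$, $c\neq1$ | $\{p\}$ | $((\frac14)^p,(-\frac14)^p)$ | $l_j,\ p+1\le j\le 2p$ |
| $D_{2p+1}$, $p\ge2$, $c$ of order 4 | $\{p,p+1\}$ | $(0,(\frac14)^{p-1},0,(-\frac14)^{p-1},0)$ | $l_j,\ p+2\le j\le 2p$ |

Each exceptional orbit has mark 2. Put $o_c=p_O$ in these cases and $o_c=\zeta_c$ in all others. The table shows that
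$$\chi(e(o_c-\zeta_c))=\pm1\qquad(\chi\in P^{w_c}).\tag{2}$$
The vertex $o=o_c$ is special: on $E^c$, the group $\hat W^c$ is generated by translations and the stabilizer of $o$. For $\mu\in I^c$ and $x\in E^c$ set
$$F_\mu(x)=\sum_{w\in\hat W^c,\ wo=o}\operatorname{sgn}(w)\exp\big(-2\pi iK(wx-o,\,x_\mu-o)\big).$$

The matrix $F_\mu(x_\lambda)$ is a constant multiple of the Kac–Peterson matrix $S^c_{\lambda\mu}$ of the orbit Lie algebra [Ka, Theorem 13.8]. Only the scale of the scalar product needs checking.

In the untwisted case the scale is fixed by one condition: pairing with $s_0(o)-o$, where $s_0$ is the affine reflection, gives minus the zeroth Dynkin label, up to an additive constant. For non-exceptional $c$, the vector $s_0(o)-o$ is the projection of $\theta$ to $E^{w_c}$, and $K(\theta,x_\lambda)$ has this form.

For exceptional $c$, the sum is a multiple of $\det\sin(2\pi u_i(\lambda)u_j(\mu)/K)$, with $4\pi$ in place of $2\pi$ in type $D$. These are the matrices of $A^{(2)}_{2l}$ and $C^{(1)}_{p-1}$. In type $D$ one could take the other end of the diagram as affine node. This changes the rows and columns by signs, which does not affect Theorem 7, since an even number of the $c_i$ have order 4.

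If $E^c$ is a point, we put $S^c=(1)$. We shall use the following standard properties.

* $F_\mu(wx)=\operatorname{sgn}(w)F_\mu(x)$ for $w\in\hat W^c$.
* $S^c=S^{c^{-1}}$ is symmetric and unitary, has finite order, and has a row without zeros.
* $S=S^1$ satisfies $S_{\nu\mu}/S_{0\mu}=\operatorname{tr}(e(-x_\mu)\,|\,V_\nu)$, where $V_\nu$ is the simple $G$-module of highest weight $\nu$.

Finally, put $D=1/S_{00}$ and $d_\mu=DS_{0\mu}$.

## 3 Outer automorphisms in the TQFT

We first recall the topological description of conformal blocks. We then express $\Theta_\gamma$ in these terms and compute the matrix of the punctured torus.

### 3.1 Standard model

Let $H_\lambda\supset V_\lambda$ be the integrable $\hat{\mathfrak g}$-module of level $k$ and highest weight $\lambda$. For $s\ge1$, let $V(C,\vec\lambda)$ be the space of coinvariants of $\mathfrak g(U)$ in $\bigotimes H_{\lambda_i}$. Linear forms on it are called blocks. The following facts are due to [TUY].

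* Adding a point of colour $0$ does not change the space.
* There is a flat connection. If a marked point $y$ moves in a coordinate disc, horizontal blocks satisfy $\partial_y\phi=\phi\circ L_{-1}$, with $L_{-1}$ acting at $y$.
* Let $\operatorname{Hom}(\nu_1\otimes\nu_2,\nu)$ be the space of horizontal blocks on the sphere with colours $\nu_1,\nu_2,\nu^*$ at $0,z,\infty$, for $z>0$. We write its elements as operators $\mathcal Y(u,z)$ from $H_{\nu_1}$ to the completion of $H_\nu$, with $u\in H_{\nu_2}$. For two nearby points, composition with these operators gives
$$V(C,\vec\lambda,\nu_1,\nu_2)^*=\bigoplus_\nu V(C,\vec\lambda,\nu)^*\otimes\operatorname{Hom}(\nu_1\otimes\nu_2,\nu).\tag{3}$$

These data define a modular category with simple objects $I$ and matrix $S$. The modular functor of conformal blocks is isomorphic to the Reshetikhin–Turaev modular functor of this category. See [BK, Chapters 5–7], and [DW] for the comparison in general.

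In particular, a closed coloured ribbon graph $\Gamma\subset U\times[0,1]$ defines an operator $O(\Gamma)$ on $V(C,\vec\lambda)$. It is composed of parallel transports of auxiliary points, inclusions and projections of (3), and insertions and removals of points of colour $0$.

**Lemma 1.** *The operators $O(\Gamma)$ span $\operatorname{End}V(C,\vec\lambda)$.*

**Proof:** Remove from $C$ an open disc around each $q_i$, and multiply by $[0,1]$. The result is a handlebody, so graphs in it span the space of its boundary. By the gluing axiom this space is $\bigoplus_{\vec\nu}V(C,\vec\nu)\otimes V(C,\vec\nu)^*$. Filling the holes with vertical ribbons of colours $\lambda_i$ is a non-zero multiple of the projection to the summand $\vec\nu=\vec\lambda$. It takes $\Gamma$ to $O(\Gamma)$. $\square$

The colours are graded by their central characters, and fusion respects the grading. Hence $\Gamma$ has a class $[\Gamma]\in H_1(U;\operatorname{Hom}(Z,\mathbb C^*))$.

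The objects $J_c=c\cdot0$, called simple currents, are invertible, and $J_c\otimes\nu\cong c\nu$. If $\vartheta$ denotes the twist, the double braiding of $J_c$ with $\nu$ is the scalar
$$\vartheta_{c\nu}\,\vartheta_{J_c}^{-1}\vartheta_\nu^{-1}=\nu(c)^{-1}.\tag{4}$$
So a $J_c$-coloured edge can be moved across any other edge at the cost of a root of unity. This root of unity is the same for all $\nu\in I^c$.

### 3.2 Gauge transformations

Let $\gamma:U\to G/Z$ be regular, and let $\xi\in H^1(U;Z)$ be the monodromy of its local lifts to $G$. Denote by $c_i$ the value of $\xi$ on a clockwise loop around $q_i$.

The expansion of $\gamma$ at $q_i$ acts on $\hat{\mathfrak g}$. This automorphism is implemented by an isomorphism $H_{\lambda_i}\to H_{c_i\lambda_i}$, unique up to a scalar. By the residue theorem, the product of these isomorphisms normalizes $\mathfrak g(U)$. It therefore induces
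$$\Theta_\gamma:V(C,\lambda_1,\dots,\lambda_s)\to V(C,c_1\lambda_1,\dots,c_s\lambda_s).$$
The maps of [FS] correspond to $C=\mathbb P^1$ and $\gamma=\prod(z-q_i)^{m_i}$, with coweights $m_i$ of sum zero.

Next we associate a graph to $\xi$. The Poincaré dual of $\xi$ is represented by:

* the $2g$ curves of a canonical homology basis, with coefficients $a_1,b_1,\dots,a_g,b_g\in Z$;
* a star whose edges end at the $q_i$ and have coefficients $c_i$.

Place these in $C\times[0,1]$ and colour them by the corresponding simple currents. Attach the star to the vertical ribbons by isomorphisms $J_{c_i}\otimes\lambda_i\to c_i\lambda_i$, and put a non-zero morphism at its centre. Let $B_\xi$ be the operator of this graph. It is invertible, since the $J_c$ are.

**Theorem 2.** *The operator $\Theta_\gamma$ is a non-zero multiple of $B_\xi$.*

**Proof:** Let $y\in U$ be an auxiliary point of colour $\nu$, and choose a lift $\tilde\gamma$ of $\gamma$ near $y$. The series $\tilde\gamma(y+t)\in G[[t]]$ acts on $H_\nu$ by a well-defined operator $g_y$. Including these operators, we extend $\Theta_\gamma$ to curves with auxiliary points. Changing the lift by $a\in Z$ multiplies the extension by $\nu(a)$.

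The extension has three properties.

1. It commutes with the insertion of a point of colour $0$, because $G[[t]]$ fixes the vacuum vector.
2. It commutes with parallel transport of $y$, the lift being continued along the path. Indeed, $[L_{-1},X\otimes f]=-X\otimes f'$ gives $\partial_yg_y=[g_y,L_{-1}]$. Thus $\partial_y\phi=\phi L_{-1}$ implies $\partial_y(\phi g_y)=\phi g_yL_{-1}$.
3. If the same lift is used at two nearby points, it preserves (3) and acts trivially on the second factors. Indeed,
$$g_y\,\mathcal Y(u,z)=\mathcal Y(g_{y+z}u,z)\,g_y$$
as series in $z$, by exponentiating the invariance of $\mathcal Y$ under $\mathfrak g[[t]]$.

Now decompose $O(\Gamma)$ into elementary operations, and choose a lift at each vertex and each critical point of $\Gamma$. Along an edge of colour $\nu$, the lift arrives multiplied by some $a\in Z$, which contributes $\nu(a)$. Hence
$$\Theta_\gamma\,O(\Gamma)=\langle\xi,[\Gamma]\rangle^{\pm1}\,O(\Gamma)\,\Theta_\gamma .$$

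Moving $\Gamma$ vertically through the graph of $\xi$ and using (4), we obtain a relation of the same form for $B_\xi$. The two exponents depend only on orientation conventions. To compare them, take for $\Gamma$ a small circle around $q_i$. It acts by a scalar determined by the colour of $q_i$, and both operators change this colour in the same way. So the two relations agree.

Therefore $B_\xi^{-1}\Theta_\gamma$ commutes with every $O(\Gamma)$. It is a scalar by Lemma 1. $\square$

### 3.3 Fixed colours

**Lifts of the diagram automorphisms**

The subgroup $L$ used below is taken from the study of almost commuting pairs in [BFM].

**Lemma 3.** *There are representatives $\dot w_c\in G$ of the $w_c$, with $\dot w_1=1$, having the following properties.*

(a) *If $i$ lies in an orbit $O$ of $c$, then $\dot w_c^{\,|O|}$ acts trivially on the root space of the linear part of $\alpha_i$.*

(b) *For $x\in E^c$, the element $\dot w_c\,e(o_c-x)$ is conjugate to $e(-x)$.*

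(c) *If $\chi\in P$ is fixed by $w_c$ and $w_{c'}$, then $\chi(\dot w_{cc'}^{-1}\dot w_c\dot w_{c'})=1$.*

**Proof:** Write $w,\zeta,o$ for $w_c,\zeta_c,o_c$. Let $L$ be the centralizer of $E^w$ in $G$. Its derived group $L'$ is simply connected. Since $w$ fixes $E^w$ pointwise, it lies in the Weyl group of $L$. Hence the maximal torus of $L'$ corresponds to $E'=(E^w)^\perp$. This subspace contains $\zeta$ and $v_c=\zeta-w\zeta$, so $c\in L'$.

Choose a representative $\dot w\in L'$ of $w$. It has finite order, because $w$ fixes no non-zero vector of $E'$. Put
$$\dot w_c=\dot w\,e(\zeta-o).$$

We begin with (b). The roots of $L$ are constant on $E^c$, which meets the interior of $\mathfrak A$. So $\zeta$ is interior to an alcove $\mathfrak A'$ of $L'$. The points of $\mathfrak A'$ parametrize the conjugacy classes of the compact form of $L'$. The map $x\mapsto wx+v_c$ fixes $\zeta$ and therefore preserves $\mathfrak A'$. It describes multiplication of conjugacy classes by $c$, and $\zeta$ is its only fixed point.

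Conjugation by $e(\zeta)$ takes $\dot w^{-1}$ to $c^{-1}\dot w^{-1}$. It follows that $\dot w^{-1}$ is conjugate in $L'$ to $e(\zeta)$. Since $e(\zeta-x)$ commutes with $L'$, the element $\dot w\,e(\zeta-x)$ is conjugate to $e(-x)$.

For (a), we first compute the action of $\dot w^{|O|}$ on the root space. Let $N$ be the order of $c$.

* If $|O|=N$, the action is trivial. Indeed, $\dot w^N$ is conjugate to $e(-N\zeta)$, which is central because $N\zeta=\sum_j v_{c^j}$.
* If $O$ consists of one long root, this root is strongly orthogonal to the roots of $L$. So $L'$ acts trivially on its root space.

Inspection of the affine diagrams shows that all other orbits occur for exceptional $c$.

* In types $B_r$ and $C_{2p}$, only the exceptional orbit remains. The group $L'$ is a product of copies of $SL_2$, with root $\varepsilon_1$ in type $B$ and roots $\varepsilon_j+\varepsilon_{2p+1-j}$ in type $C$. The root space is the zero weight space of a three-dimensional module for one factor, and is fixed by the others. So $\dot w$ acts by $-1$.
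* In type $D_{2p+1}$, the remaining roots are $\varepsilon_i-\varepsilon_{i+1}$ with $2\le i\le 2p-1$, and their orbits have two elements. Here $L'=\mathrm{Spin}_6\times SL_2^{p-1}$, the first factor acting on the coordinates $1,p+1,2p+1$. In the vector representation, $\dot w^2$ is $-1$ on the weight spaces of all other coordinates. It is $+1$ on those of $\pm\varepsilon_{p+1}$, which are two dual isotropic lines exchanged by $\dot w$. So the action is $-1$ for $i=p,p+1$ and $+1$ otherwise.

Thus $\dot w^{|O|}$ acts by $-1$ for an exceptional orbit and by $+1$ for every other. By (1), the same holds for $e(\zeta-o)^{|O|}$. This proves (a).

For (c), extend $\chi$ to a character of its centralizer in $G$. This centralizer contains the groups $L$ belonging to $c$, $c'$ and $cc'$, and $\chi$ is trivial on their derived groups. So $\chi(\dot w_c)=\chi(e(\zeta_c-o_c))$. This is $1$ for non-exceptional $c$. For exceptional $c$ it is a sign by (2), the same for $c$ and $c^{-1}$. When exceptional elements exist, they form the complement of a subgroup of index two in $Z$. The claim follows. $\square$

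**Choice of vertices**

Consider the map $\gamma_c(t)=t^{-v_c}\dot w_c$ from $\mathbb C^*$ to $G/Z$, with its obvious lift to $G$ along $t>0$. It permutes the simple root spaces of $\hat{\mathfrak g}$ according to $c$. By Lemma 3(a), it permutes suitably scaled Chevalley generators. So it is a diagram automorphism.

Fix highest weight vectors in all $H_\lambda$. Let $\tau_c:H_\lambda\to H_{c\lambda}$ be the map implementing $\gamma_c$ that preserves them. The construction of section 3.2, applied on the sphere, gives an isomorphism
$$\Phi_c:\operatorname{Hom}(\lambda\otimes\nu,\lambda')\to\operatorname{Hom}(c\lambda\otimes\nu,c\lambda'),\qquad(\Phi_c\mathcal Y)(u,z)=\tau_c\,\mathcal Y(g_z^{-1}u,z)\,\tau_c^{-1}.$$
This is a form of Li's twisting of intertwining operators [Li]. Let $\iota_\lambda:0\otimes\lambda\to\lambda$ be the unit constraint, and put
$$\beta_{c,\lambda}=\Phi_c(\iota_\lambda):J_c\otimes\lambda\to c\lambda .$$

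**Lemma 4.** *For $f\in\operatorname{Hom}(\lambda\otimes\nu,\lambda')$,*
$$\Phi_c(f)\,(\beta_{c,\lambda}\otimes1)=\beta_{c,\lambda'}\,(1\otimes f).\tag{5}$$
*Moreover, there are isomorphisms $m_{c,c'}:J_c\otimes J_{c'}\to J_{cc'}$, independent of $\mu$, such that*
$$\beta_{c,\mu}\,(1\otimes\beta_{c',\mu})=\beta_{cc',\mu}\,(m_{c,c'}\otimes1)\qquad\text{for all }\mu\in I^c\cap I^{c'}.\tag{6}$$

**Proof:** Consider horizontal blocks with colours $0,\lambda,\nu,\lambda'^*$ at the points $0<z_1<z_2<\infty$. We apply $\gamma_c$ to the equality
$$f\,(\iota_\lambda\otimes1)=\iota_{\lambda'}\,(1\otimes f).$$
The left side is a product of two operators $\mathcal Y$. By the formula for $\Phi_c$, it is sent to the product of their transforms, the inner factors $\tau_c^{-1}\tau_c$ cancelling. On the right side, $f$ fuses $z_1$ with $z_2$. It is unchanged, by property 3 in the proof of Theorem 2. This gives (5).

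Now let $\mu,\mu'$ be fixed by $c$ and $c'$. We have $\gamma_c\gamma_{c'}=\gamma_{cc'}h$ with $h=\dot w_{cc'}^{-1}\dot w_c\dot w_{c'}\in T$. Hence $\tau_c\tau_{c'}=\mu(h)^{-1}\tau_{cc'}h$ on $H_\mu$. Blocks are invariant under $h$. So on $\operatorname{Hom}(\mu\otimes\nu,\mu')$,
$$\Phi_c\Phi_{c'}=(\mu-\mu')(h)\,\Phi_{cc'}=\Phi_{cc'},$$
by Lemma 3(c).

For each single $\mu$, equation (6) defines an isomorphism $m^\mu_{c,c'}$. By (5), the ratio of $\Phi_c\Phi_{c'}$ to $\Phi_{cc'}$ is $m^{\mu'}_{c,c'}/m^\mu_{c,c'}$. Choosing $\nu$ with $\operatorname{Hom}(\mu\otimes\nu,\mu')\ne0$, we find $m^\mu_{c,c'}=m^{\mu'}_{c,c'}$. $\square$

**The punctured torus**

Let $\lambda,\mu\in I^c$. Take the Hopf link with these colours whose value is $DS_{\lambda\mu}$. Add a $J_c$-coloured edge, leaving the $\mu$-component through $\beta_{c,\mu}^{-1}$ and entering the $\lambda$-component through $\beta_{c,\lambda}$. Denote the value of this graph by $D\tilde S^c_{\lambda\mu}$. By (4), another position of the edge changes the whole matrix by one root of unity.

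The $\beta_{c,\lambda}$ form a basis of the space of a torus with one puncture of colour $J_c$. In this basis $\tilde S^c$ is the matrix of the modular $S$-transformation, or of its inverse, according to conventions. Its fourth power is a power of the twist of $J_c$ [BK, Section 3.1]. So it has finite order.

**Theorem 5.** *We have $\tilde S^c=\kappa_cS^c$, where $\kappa_c$ is a root of unity.*

We need an equivariant Kac–Walton formula. Hong [Ho] used Teleman's vanishing theorem in a similar way for automorphisms of the finite Dynkin diagram. For $\chi\in P^{w_c}$, let $t_\nu(\chi)$ be the trace of $\dot w_c$ on the $\chi$-weight space of $V_\nu$.

**Lemma 6.** *For $\lambda,\lambda'\in I^c$ and $\nu\in I$, the trace of $\Phi_c^{-1}$ on $\operatorname{Hom}(\lambda\otimes\nu,\lambda')$ is*
$$N(\nu)_{\lambda\lambda'}=\sum_{w\in\hat W^c}\operatorname{sgn}(w)\,t_\nu\big(K(x_{\lambda'}-wx_\lambda)\big).$$

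**Proof:** Let $M=H_\lambda\otimes V_\nu$, where loops act on $V_\nu$ by evaluation at $t=1$. Let $\hat{\mathfrak n}=\mathfrak n_-\oplus t^{-1}\mathfrak g[t^{-1}]$ be the negative part of $\hat{\mathfrak g}$.

By Teleman's theorem [Te], the module $V_{\lambda'}$ does not occur in $H_j(t^{-1}\mathfrak g[t^{-1}],M)$ for $j>0$. For $j=0$ its multiplicity space is dual to $\operatorname{Hom}(\lambda\otimes\nu,\lambda')$. By Kostant's theorem, dominant weights occur in the $\mathfrak n_-$-homology of a $G$-module only in degree zero. The Hochschild–Serre sequence then shows that the part of $H_*(\hat{\mathfrak n},M)$ of $T$-weight $\lambda'$ is concentrated in degree zero.

This part is dual to $\operatorname{Hom}(\lambda\otimes\nu,\lambda')$, by taking the highest weight coefficient of $\mathcal Y(\cdot,1)$. Under this duality $\Phi_c^{-1}$ is the transpose of $\tau_c\otimes\dot w_c$. So the required trace is the Lefschetz number of $\tau_c\otimes\dot w_c$ in weight $\lambda'$.

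Filter the complex $\Lambda\hat{\mathfrak n}\otimes H_\lambda\otimes V_\nu$ by the principal degree of the first two factors, measured downwards from the highest weight. The filtration is invariant, exhaustive and bounded below. The part of the differential that acts on $V_\nu$ lowers it strictly. So the first term of the spectral sequence is $H_*(\hat{\mathfrak n},H_\lambda)\otimes V_\nu$.

By [GL], $H_*(\hat{\mathfrak n},H_\lambda)$ has one line for each $w\in\hat W$, of degree $\ell(w)$ and $T$-weight $Kwx_\lambda-\rho$. In particular, the first term is finite-dimensional in weight $\lambda'$. The automorphism takes the line of $w$ to that of $cwc^{-1}$. So only $w\in\hat W^c$ contribute.

It remains to find the scalar on these lines. Write $\operatorname{ch}^c$ for the character with $\tau_c$ inserted. The twining character formula [FSS1, FRS] states that
$$\operatorname{ch}^cH_\lambda\,/\operatorname{ch}^cU(\hat{\mathfrak n})=\sum_{w\in\hat W^c}\operatorname{sgn}(w)\,e^{w(\hat\lambda+\hat\rho)-\hat\rho},$$
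where hats denote affine weights. The left side is the twisted Euler characteristic of $\Lambda\hat{\mathfrak n}\otimes H_\lambda$. Hence the scalar on the line of $w$ is $(-1)^{\ell(w)}\operatorname{sgn}(w)$, and the formula follows. $\square$

**Proof of Theorem 5:** In the graph defining $\tilde S^c_{\lambda\mu}$, add a $\nu$-coloured parallel of the $\lambda$-component, on the side opposite to the $J_c$-edge. This is a meridian of the $\mu$-component, so it multiplies the value by $S_{\nu\mu}/S_{0\mu}$. Alternatively, we can fuse it with $\lambda$ and apply (5). We get
$$\sum_{\lambda'}N(\nu)_{\lambda\lambda'}\,\tilde S^c_{\lambda'\mu}=\frac{S_{\nu\mu}}{S_{0\mu}}\,\tilde S^c_{\lambda\mu}.\tag{7}$$

We show that $S^c$ satisfies the same equations. By Lemma 3(b),
$$\sum_\chi t_\nu(\chi)\,e^{-2\pi i(\chi,\,x-o)}=\operatorname{tr}(e(-x)\,|\,V_\nu)\qquad(x\in E^c).\tag{8}$$
The right side is invariant under $\hat W^c$. Since $o$ is special, $t_\nu$ is invariant under the linear parts of all elements of $\hat W^c$.

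The points $w^{-1}x_{\lambda'}$ run once through the points of $E^c\cap P/K$ off the walls, and $F_\mu$ vanishes on the walls. Lemma 6 and (8) therefore give
$$\sum_{\lambda'}N(\nu)_{\lambda\lambda'}F_\mu(x_{\lambda'})=\sum_\chi t_\nu(\chi)\,F_\mu(x_\lambda+\chi/K)=\frac{S_{\nu\mu}}{S_{0\mu}}\,F_\mu(x_\lambda).$$

Thus the columns of $S^c$ form a basis of common eigenvectors of the $N(\nu)$. Their systems of eigenvalues are distinct, because $S$ is invertible. By (7), $\tilde S^c_{\lambda\mu}=\kappa(\mu)S^c_{\lambda\mu}$ for some numbers $\kappa(\mu)$. In the same way, $\tilde S^{c^{-1}}_{\lambda\mu}=\kappa'(\mu)S^c_{\lambda\mu}$.

Now reverse the direction of the $J_c$-edge, using (6) with $c'=c^{-1}$. This shows that $\tilde S^c$ is a constant multiple of the transpose of $\tilde S^{c^{-1}}$. Since $S^c$ is symmetric,
$$\kappa(\mu)\,S^c_{\lambda\mu}=\mathrm{const}\cdot\kappa'(\lambda)\,S^c_{\lambda\mu}.$$
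Taking a row without zeros, we see that $\kappa$ is constant. It is a root of unity, because $S^c$ and $\tilde S^c$ both have finite order. $\square$

## 4 Refined Verlinde formulas

### 4.1 Traces

Let $Z_\xi\subset Z$ be the image of $\xi$. It is generated by the $a_j$, $b_j$ and $c_i$.

**Theorem 7.** *Suppose that $c_i\lambda_i=\lambda_i$ for all $i$. Then $\Theta_\gamma$ has a normalization of finite order for which*
$$\operatorname{tr}\Theta_\gamma=\sum_{\mu\in I^{Z_\xi}}S_{0\mu}^{\,2-2g-s}\prod_{i=1}^sS^{c_i}_{\lambda_i\mu}.\tag{9}$$

**Proof:** By Theorem 2 we may work with $B_\xi$. We attach its star by the vertices $\beta_{c_i,\lambda_i}$. The trace of $B_\xi$ is the invariant of $C\times S^1$ containing the circles $q_i\times S^1$ and the graph of $\xi$.

We use the surgery presentation of [Be, proof of Theorem 7]. Draw $C$, with a small disc removed, as a disc with $2g$ bands. One curve of the graph runs over each band. The surgery link consists of the boundary $\ell$ of this surface and a small circle around each band. Its linking matrix is zero. The circles $q_i\times S^1$ are meridians of $\ell$. We orient $\ell$ so that it forms with each of them the Hopf link used for $\tilde S^c$. Then
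$$\operatorname{tr}B_\xi=D^{-2g-2}\sum_{\mu\in I} d_\mu\,\langle\mu\rangle .$$
Here $\langle\mu\rangle$ is the value of the diagram in which $\ell$ has colour $\mu$ and the small circles have the Kirby colour $\sum d_\nu\,\nu$.

A circle with the Kirby colour acts on the strands inside it as $D^2$ times the projector onto colour $0$. Each small circle surrounds two opposite $\mu$-strands and one strand of some colour $J_a$. So it gives zero unless $a\mu=\mu$. Similarly, the $i$-th meridian and the piece of $\ell$ inside it define a morphism $J_{c_i}\otimes\mu\to\mu$, which is zero unless $c_i\mu=\mu$. Hence only $\mu\in I^{Z_\xi}$ contribute.

If there is no such colour, both sides of (9) vanish. A normalization of finite order exists, because $B_\xi^{|Z|}$ commutes with all $O(\Gamma)$ and is a scalar.

Assume now that $I^{Z_\xi}\ne\emptyset$. By (6), the products $m_{c,c'}$ are associative on $Z_\xi$. They identify the category generated by these $J_c$ with that of $Z_\xi$-graded vector spaces. The braiding becomes a bicharacter and the pivotal structure a character. Consequently, a closed graph in a ball, with these colours and vertices $m^{\pm1}$, has a root of unity as its value.

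We build the centre of the star from the $m^{-1}$. Then $B_\xi$ has finite order. To see this, put $N=|Z_\xi|$ and fuse the $N$ parallel copies of each edge in $B_\xi^N$. By (6), the $N$ vertices on each vertical ribbon fuse to the identity. What remains is a closed graph of the kind just described, and the crossing changes cost roots of unity.

Finally, we compute $\langle\mu\rangle$ for $\mu\in I^{Z_\xi}$. By (4), the edges coloured by simple currents can be moved at the cost of roots of unity independent of $\mu$. Up to such factors, we make two replacements.

* A small circle gives the factor $D^2/d_\mu$. Its band is cut, and the two ends of the $J_a$-strand are attached to $\ell$ by $\beta_{a,\mu}$ and $\beta_{a,\mu}^{-1}$.
* The $i$-th meridian is replaced by $(\tilde S^{c_i}_{\lambda_i\mu}/S_{0\mu})\,\beta_{c_i,\mu}$. The coefficient is found by composing with $\beta_{c_i,\mu}^{-1}$ and taking the trace.

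After all bands are cut, $\ell$ is a zero-framed unknot. By (6), the vertices on it fuse to the identity. This leaves the unknot, of value $d_\mu$, and a closed graph with vertices $m^{\pm1}$ that does not depend on $\mu$. Since
$$D^{-2g-2}\,d_\mu^2\,(D^2/d_\mu)^{2g}=S_{0\mu}^{\,2-2g},$$
we obtain
$$\operatorname{tr}B_\xi=\eta\sum_{\mu\in I^{Z_\xi}}S_{0\mu}^{\,2-2g-s}\prod_i\tilde S^{c_i}_{\lambda_i\mu},\tag{10}$$
with a root of unity $\eta$. By Theorem 5, the operator $\eta^{-1}\prod_i\kappa_{c_i}^{-1}\cdot B_\xi$ has finite order and satisfies (9). $\square$

**Example:** Let $G=SL_N$ with $N\mid k$. Take $N$ points on the sphere, all of colour $\mu=(k/N)\rho$, and let all $c_i$ equal one generator of $Z$. The only fixed colour is $\mu$, and $S_{0\mu}=(N/K)^{(N-1)/2}$. So the trace is $(K/N)^{(N-1)(N-2)/2}$. For $N=3$ this is the dimension $k/3+1$ of the space, and $\Theta_\gamma$ is a scalar.

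### 4.2 Non-simply connected groups

Let $G'=G/Z'$ with $Z'\subset Z$, and let $s\geq0$. Let $\mathcal M^d$ be the stack of $G'$-bundles of topological type $d\in Z'$, with Borel reductions at $q_1,\dots,q_s$. Choose a further point $q_0$ and put $\lambda_0=J_d$.

By [LS, BLS], $\mathcal M^d$ is the quotient of $\mathrm{Gr}^d\times(G/B)^s$ by $G'(C-q_0)$. Here $\mathrm{Gr}^d$ is the component of $t^{-v_d}$ in the affine Grassmannian. Let $\mathcal L$ be a line bundle on $\mathcal M^d$ of level $k$ and weights $\lambda_1,\dots,\lambda_s\in I$. The sections of its pull-back form the dual of $H_{\lambda_0}\otimes\bigotimes_{i\ge1}V_{\lambda_i}$. Those invariant under the neutral component of $G'(C-q_0)$ form $V(C,\lambda_0,\dots,\lambda_s)^*$. The group of components is $H^1(C;Z')=Z'^{\,2g}$.

For $a,b\in Z'$ put
$$\eta(a,b)=\frac1{|I^a\cap I^b|}\sum_{\nu\in I^b}\nu(a),$$
and put $\eta(a,b)=0$ if $I^a\cap I^b$ is empty.

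**Corollary 8.** *There is a character $\psi_{\mathcal L}$ of $Z'^{\,2g}$ such that*
$$\dim H^0(\mathcal M^d,\mathcal L)=\frac1{|Z'|^{2g}}\sum_{\xi=(a_j,b_j)}\psi_{\mathcal L}(\xi)\prod_{j=1}^g\eta(a_j,b_j)\sum_{\mu\in I^{Z_\xi}}S_{0\mu}^{\,1-2g-s}\prod_{i=0}^sS_{\lambda_i\mu}.$$
*Twisting $\mathcal L$ by the line bundle of a character of $H^1(C;Z')$ multiplies $\psi_{\mathcal L}$ by that character. In particular, every character occurs.*

**Proof:** Here all $c_i$ are trivial, so $B_\xi$ is a product of $2g$ curve operators. In the proof of (10), different handles occupy disjoint arcs of $\ell$. So $\eta$ is a product of $g$ factors, each depending only on one pair $(a,b)$.

We find this factor on the torus. With a suitable orientation, one curve multiplies the basis vector $\nu$ by $\nu(a)$, and the other takes $\nu$ to $b^{\pm1}\nu$. The trace is $\sum_{\nu\in I^b}\nu(a)$. Comparison with (10) shows that the factor is $\eta(a,b)$.

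If the space of blocks is zero, all traces vanish and the formula holds for every character. Otherwise, $\mathcal L$ defines a linear action of $H^1(C;Z')$ on it, whose invariants are $H^0(\mathcal M^d,\mathcal L)$. By Schur's lemma, an element $\gamma^{-1}$ of $G'(C-q_0)$ acts by a multiple of the transpose of $\Theta_\gamma$. By Theorem 2, the operators $B_\xi$ therefore commute.

Each curve operator is multiplicative in its colour. Hence $\xi\mapsto B_\xi$ is also a linear action, and the two actions differ by a character. Averaging the traces gives the formula. The last assertion follows from the construction. $\square$

**Example:** Take $G'=SO(3)$, the trivial topological type, $s=0$ and $K\equiv0\pmod4$. The only colour fixed by $Z$ is $\mu=K/2-1$. It is odd, and $S_{0\mu}^2=2/K$. So $\eta(a,b)$ is $-1$ when $a$ and $b$ are both non-trivial, and $1$ otherwise. The corollary gives
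$$4^{-g}\Big(\dim V(C,0)+(K/2)^{g-1}(\pm2^g-1)\Big),$$
where the sign is determined by an Arf invariant. These are the dimensions of the spin summands in [BHMV] and [Be, Theorem 7].

## 5 Concluding remarks

The operator $\Theta_\gamma$ is defined only up to a scalar, and the condition of finite order leaves a root of unity free. Theorem 7 is stated accordingly. Formula (10) holds for the normalization given by the graph, but we have not tabulated its constants when some $c_i$ are non-trivial.

Corollary 8 gives the dimensions for all twists of a line bundle at once, including the odd powers of Pfaffian line bundles. We have not given a rule for reading off $\psi_{\mathcal L}$ from a geometric construction of $\mathcal L$. For $SL_2$, the lifts of the involutions are described in [AM] by the Weil pairing of order four. We do not know the analogous description for other groups.
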